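\documentclass{amsart}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[Brunet-Derrida Systems]{On the selection principle and its rate for Brunet-Derrida particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study systems of $N$ particles on the line which move and branch, the population being kept constant by removal of the leftmost particles. For large $N$ such a system follows a nonlinear equation with a family of traveling waves. We prove that the stationary particle cloud converges to the wave of minimal speed, for every non-lattice displacement law satisfying the usual moment conditions, in discrete and in continuous time. This selection principle was known for Brownian particles. For Brownian particles, and for log-concave displacements in discrete time, we also prove that the expected Wasserstein distance to the minimal wave has exact order $(\log N)^{-2}$.
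\end{abstract}

\maketitle

\section{Introduction.}
In \cite{bd1,bd2} Brunet and Derrida asked how a front of Fisher-KPP type changes when it is made of finitely many particles. The standard models for this question \cite{bg,bdmm,dr,ma} have $N$ particles $x_1(t)\ge\cdots\ge x_N(t)$ on the line, which reproduce and are selected by position. We consider two classes of them.

In the {\it discrete time model}, or $N$-branching random walk, a particle at $x$ is replaced in each generation by children at $x+y,\ y\in\mathcal L$. Each particle uses an independent copy of the point process $\mathcal L$, and the $N$ rightmost children are kept. We assume that the number of points of $\mathcal L$ is at least $1$, and has finite variance and mean $m>1$. The mean measure of $\mathcal L$ is written as $m\mu$, where $\mu$ is a probability measure.

In the {\it continuous time model} the particles move as independent copies of a L\'evy process. Each gives birth at rate $1$ to a child, whose displacement from the parent has a law $\rho$. At every birth the leftmost of the $N+1$ particles is removed. Let $\xi_t$ be the sum of the L\'evy process and an independent compound Poisson process with rate $1$ and jump law $\rho$. We set $m=e$ and let $\mu$ be the law of $\xi_1$. Brownian motion with $\rho=\delta_0$ gives the $N$-branching Brownian motion ($N$-BBM) of \cite{ma}. The case of no motion is the model of Durrett and Remenik \cite{dr}.

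In both models we let $\xi$ be a random variable with law $\mu$, and describe the particles by their empirical tail
\be\label{A1}
U^N_t(x) \ = \ \frac1N\,\#\{i \ : \ x_i(t)>x\} \ .
\ee
For large $N$ this function approximately solves a recursion $U_{n+1}=\Phi U_n$. In discrete time
\be\label{B1}
\Phi u \ = \ \min\{1,\,mPu\} \ , \qquad Pu(x) \ = \ \E\,u(x-\xi) \ .
\ee
In continuous time $\Phi$ is a limit of products of such maps, defined in $\S2$. For the $N$-BBM it is the time one map of the free boundary problem studied in \cite{bbp,dfps}.

A {\it traveling wave} of speed $v$ is a non-increasing right continuous function $W$ with $W(-\infty)=1$, $W(\infty)=0$ and $\Phi W=W(\cdot-v)$. Let $\La(\la)=\log(m\,\E e^{\la\xi})$. We assume throughout that
\be\label{C1}
\begin{gathered}
\E|\xi|<\infty, \quad \mu \text{ is not carried by any set } a+b\Z, \\
\La \text{ is finite near some } r>0 \text{ at which } r\La'(r)=\La(r),
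\end{gathered}
\ee
and we set $v^*=\La(r)/r$. In the classical examples there is a wave for every speed $v\ge v^*$. Which of them describes a solution at large time depends on the tail of the initial data.

We say that the particle system is {\it stationary} if the law of its configuration, taken modulo translations, is the same at all integer times. Its speed $v_N$ is then the expected displacement of the center of mass in unit time. The {\it weak selection principle} states that $v_N\to v^*$, and it is well understood. Durrett and Remenik proved it for their model. For binary branching with independent steps, B\'erard and Gou\'er\'e \cite{bg} proved the Brunet-Derrida formula $v^*-v_N\sim \pi^2r\La''(r)/(2\log^2N)$.

The {\it strong selection principle} states that the stationary cloud itself converges to the wave of speed $v^*$. This problem was raised by Maillard \cite{ma} and by Groisman and Jonckheere \cite{gj}. J. Berestycki and Tough \cite{bt} solved it for the $N$-BBM, following work of Tough \cite{to} on a Fleming-Viot system. Their proof uses the steepness order of Kolmogorov, Petrovskii and Piskunov \cite{kpp}. The heat kernel preserves this order, but a general displacement law does not. To our knowledge the problem has remained open for branching random walks and for the Durrett-Remenik model, and no rate of convergence has been obtained in any case.

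In $\S3$ we prove the strong selection principle for general displacements:
\begin{theorem}\label{T1}
Consider either model and assume (\ref{C1}). There is a traveling wave $W$ of speed $v^*$. It is continuous and unique up to translation, and no wave has smaller speed. For every $N$ the particle system has a stationary law, and for any choice of stationary laws
\be\label{D1}
\lim_{N\to\infty}\ \E\Big[\,\inf_{a\in\R}\ \sup_{x\in\R}\,|U^N_0(x+a)-W(x)|\,\Big] \ = \ 0 \ .
\ee
\end{theorem}

The rest of the paper concerns the rate of selection. We measure it by the Wasserstein distance modulo translations,
\be\label{E1}
d(U,U') \ = \ \inf_{a\in\R}\int_{-\infty}^\infty|U(x+a)-U'(x)| \ dx \ .
\ee
In $\S5$ we prove:
\begin{theorem}\label{T2}
Consider the $N$-BBM, or a discrete time model satisfying (\ref{C1}) in which $\mu$ has a log-concave density. There are constants $c,C,N_0>0$ such that for $N\ge N_0$ every stationary law satisfies
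\be\label{F1}
\frac{c}{(\log N)^2} \ \le \ \E\,d(U^N_0,W) \ \le \ \frac{C}{(\log N)^2} \ .
\ee
\end{theorem}

The proofs have parallels in the work of Conlon, Dabkowski and Wu \cite{cdw} on selection by diffusion in the Carr-Penrose model of coarsening. They view the equation as the evolution of a random variable, and write the growth rate of its mean as a function of its shape. They bound this rate at each time, rather than on average, by propagating log-concavity with a maximum principle. At infinity they compare with the linear equation on the whole line. The selected solution is the case of equality in the log-concavity inequality. They also obtain a logarithmic rate of selection for an intermediate model which preserves log-concavity.

We follow them in using log-concavity for the rate, although none of the estimates of \cite{cdw} apply here. Our bound at each time is Proposition \ref{P1}. It says that for a solution defined at all times, no quantile can move more slowly than $v^*$. A finite population has mean speed at most $v^*$, so its limit must be the case of equality. The idea of playing a bound on the mean rate against a property of the limit equation is due to \cite{bt,to}. For Theorem \ref{T2} the intermediate model is a version of the cutoff equation of \cite{bd1}, modified so that it preserves log-concavity. In $\S4$ log-concavity is what makes comparison with this model stable under the noise of the particle system.

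\section{The Particle Systems and their Limit Equation}
Constants $c,C>0$ do not depend on $N$ and may change from line to line. We subtract $v^*t$ from all positions, so from now on
\be\label{A2}
v^* \ = \ 0, \qquad \La(r) \ = \ \La'(r) \ = \ 0 \ .
\ee
Then $\tilde\mu(dy)=me^{ry}\mu(dy)$ is a probability measure with mean $0$ and variance $\sigma^2\in(0,\infty)$. We write $\tilde\PP,\tilde\E,\tilde P$ when $\mu$ is replaced by $\tilde\mu$. If $S_k$ is a sum of $k$ independent copies of $\xi$, then
\be\label{B2}
m^k\,\PP(S_k\ge y) \ = \ \tilde\E[e^{-rS_k};\,S_k\ge y] \ , \qquad mP(e^{-r\cdot}f) \ = \ e^{-r\cdot}\tilde Pf \ .
\ee

Let $\T$ be the set of non-increasing right continuous functions $U:\R\to[0,1]$. It is compact and metrizable for convergence at points of continuity. We call $U$ {\it proper} if $U(-\infty)=1$ and $U(\infty)=0$. A proper $U$ has a non-increasing quantile function $Q_U$ on $(0,1)$, determined by
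\be\label{C2}
Q_U(p)\le x \quad\text{if and only if}\quad U(x)\le p \ .
\ee
Its mean, when finite, is $\langle U\rangle=\int_0^1Q_U(p)\,dp$. Also $\|U-U'\|_1=\int_0^1|Q_U-Q_{U'}|\,dp$.

For Borel functions $u:\R\to[0,1]$ let $A_tu=\min\{1,m^tu\}$ and $A=A_1$, so that $\Phi=AP$ in discrete time. In continuous time we use the upper and lower barriers of \cite{dfps}. Let $P_tu(x)=\E\,u(x-\xi_t)$, and for $J$ a power of $2$ set
\be\label{D2}
\Phi_J^+ \ = \ (A_{1/J}P_{1/J})^J \ , \qquad \Phi_J^- \ = \ (P_{1/J}A_{1/J})^J \ .
\ee
Jensen's inequality gives $P_tA_t\le A_tP_t$. Hence $\Phi_J^-\le\Phi_J^+$, and when $J$ is doubled $\Phi_J^+$ decreases and $\Phi_J^-$ increases. From $u\le A_tu\le e^tu$ we get $\Phi_J^+\le e^{1/J}\Phi_J^-$. The two sequences therefore converge uniformly to a common limit, which we denote by $\Phi$.

In both models $\Phi$ is monotone and concave, commutes with translations, and maps $\T$ to itself, since each factor in (\ref{D2}) has these properties. In the same way
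\be\label{E2}
Pu \ \le \ PAu \ \le \ \Phi u \ \le \ APu \ \le \ mPu \ , \qquad |\Phi u-\Phi u'| \ \le \ mP|u-u'| \ .
\ee
In particular $\Phi$ is continuous on $\T$, and $\Phi u=mPu$ when $\sup u\le1/m$. On comparing $U\in\T$ with $a1_{(-\infty,x]}$ we obtain
\be\label{F2}
\Phi^kU(x+y) \ \ge \ a\,m^k\,\PP(S_k\ge y) \qquad\text{if } \ 0\le a\le\min\{U(x),m^{-k}\} \ .
\ee

We use two standard couplings \cite{bg,dfps,dr}. The first embeds the particle system in the {\it free system}, where no particle is removed. At time $t$ the free descendants of one particle have expected number $m^t$. The mean measure of their ancestral paths is $m^t$ times the law of the walk $S$, or of the process $\xi_\cdot$ in continuous time.

The second is the {\it rank coupling}. Say that a configuration of $N$ particles dominates one of $N'\le N$ particles if, for each $i\le N'$, its $i$th particle from the right is at least as large as the $i$th particle of the other. We pair particles of equal rank, give them the same increments and births, and pair again after each birth or generation. Domination is then preserved if both systems follow the $N$ particle dynamics. In continuous time it is also preserved if the second system is free, with births suppressed once it has $N$ particles.

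It follows that the configuration at time $1$ dominates $\{x_i(0)+\zeta_i\}$, where the $\zeta_i$ are independent with a common law bounded by $m\mu$. In continuous time $\zeta_i$ is an increment of the motion. In discrete time it is the displacement of the rightmost child. Monotone matching minimizes convex costs, so for $b\ge0$ and any initial configuration
\be\label{G2}
\E\int_0^1\big[Q_{U^N_0}(p)-Q_{U^N_1}(p)-b\big]_+\,dp \ \le \ m\,\E[-\xi-b]_+ \ .
\ee
The two couplings also give
\be\label{H2}
\E\,U^N_1 \ \le \ mPU^N_0 \ , \qquad \E\,[1-U^N_1] \ \le \ mP(1-U^N_0) \ .
\ee

The next two lemmas are versions of arguments in \cite{dfps,dr} and \cite{bg} respectively.
\begin{lem}\label{L1}
For every initial configuration, $\E\|U^N_1-\Phi U^N_0\|_\infty\le CN^{-1/6}$.
\end{lem}
\begin{proof}
Run a free system from at most $N$ particles for a time at most $1$. Let $NY(x)$ be the number of its particles to the right of $x$. The variables $Y(x)$ and $Y(x-)$ have variance at most $C/N$. We cut $\R$ into at most $K+1$ intervals, on the interior of which the monotone function $\E Y$ varies by at most $m/K$. Considering the end points, and taking $K$ of order $N^{1/3}$, we get
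\be\label{I2}
\E\|Y-\E Y\|_\infty \ \le \ m/K+C(K/N)^{1/2} \ \le \ CN^{-1/3} \ .
\ee
In discrete time $U^N_1=\min\{1,Y\}$ and $\E Y=mPU^N_0$, so the result follows.

In continuous time let $\delta=1/J$. The first coupling and (\ref{I2}) give $U^N_\delta\le A_\delta P_\delta U^N_0$, up to an error whose supremum has expectation at most $CN^{-1/3}$. For a lower bound we start a free system from the rightmost $\lfloor e^{-\delta}N\rfloor$ particles. At time $\delta$ it has $\E Y=P_\delta A_\delta U_0^N+O(1/N)$. Suppressing births once it has $N$ particles deletes at most $C\sqrt N$ particles on average. The rank coupling therefore gives $U^N_\delta\ge P_\delta A_\delta U^N_0$, up to an error of the same size. Both maps have Lipschitz constant $e^\delta$ in the supremum norm. After $J$ steps we have $\E\|U^N_1-\Phi U^N_0\|_\infty\le C(JN^{-1/3}+1/J)$, and we take $J$ of order $N^{1/6}$.
\end{proof}

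Let $D_n=x_1(n)-x_N(n)$ be the diameter of the cloud, and let $M_n=N^{-1}\sum_ie^{rx_i(n)}$.
\begin{lem}\label{L2}
Stationary laws exist. Each of them satisfies $\E D_0<\infty$ and
\be\label{J2}
rn\,v_N \ = \ \E\log(M_n/M_0) \ \le \ 0 \ , \qquad n\ge1 .
\ee
Under the assumptions of Theorem \ref{T2} one has $\E D_0\le C\log N$ for $N\ge2$.
\end{lem}
\begin{proof}
Choose $k$ so that one particle has more than $N$ free descendants at time $k$ with probability at least $1/2$. The number of descendants divided by $m^k$ has an almost surely positive limit, so we can take $k\le C\log(N+1)$. Let $B$ be the largest absolute displacement along the ancestral paths of the free system up to time $k$. Bounding the maximum by a sum over paths gives $\E B<\infty$. Under the assumptions of Theorem \ref{T2} we have $\E e^{\la|\xi|}<\infty$ for small $\la>0$. Doob's inequality then gives $\E e^{\la B}\le NC^k$ for some $\la>0$, whence $\E B\le C\log N$.

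Suppose the rightmost initial particle has more than $N$ free descendants at time $k$. Then one of its descendants is removed at some time $s\le k$, and all survivors at time $s$ are at least $x_1(0)-B$. At time $k$ all particles lie in $[x_1(0)-3B,\,x_1(0)+B]$, so $D_k\le4B$. In every case $D_j\le D_0+2B$ for $j\le k$. Hence for each initial configuration
\be\label{K2}
\E D_k \ \le \ D_0/2+4\,\E B \ , \qquad \E D_{jk} \ \le \ 2^{-j}D_0+8\,\E B \ .
\ee
The rank coupling and translation invariance show that the supremum distance between two ordered configurations does not increase. The chain modulo translations is therefore Feller. By (\ref{K2}) its time averaged laws are tight, so a stationary law exists. For a stationary law and any $b>0$, (\ref{K2}) gives $\E\min\{D_0,b\}\le\E\min\{2^{-j}D_0+8\E B,\,b\}$. Letting $j\to\infty$ and then $b\to\infty$, we get $\E D_0\le8\E B$.

The sequence $r^{-1}\log M_n-\langle U^N_n\rangle$ is stationary and bounded in absolute value by $D_n$. This gives the equality in (\ref{J2}). The first coupling and $\La(r)=0$ give $\E[M_n/M_0]\le1$, and the inequality follows from Jensen's inequality.
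\end{proof}

\section{Entire Solutions of the Limit Equation-Proof of Theorem 1.1}
An {\it entire solution} is a sequence $U_n\in\T,\ n\in\Z$, with $U_{n+1}=\Phi U_n$. We compare two of them by means of the concavity of $\Phi$. Suppose that $V_n\ge\theta U_n$ for all $n$, where $0\le\theta<1$, and set
\be\label{A3}
Z_n \ = \ \min\Big\{1,\ \frac{V_n-\theta U_n}{1-\theta}\Big\} \ .
\ee
Then $V_n\ge\theta U_n+(1-\theta)Z_n$, whence $V_{n+1}\ge\theta U_{n+1}+(1-\theta)\Phi Z_n$. From (\ref{E2}) we conclude that
\be\label{B3}
Z_{n+1} \ \ge \ \Phi Z_n \ \ge \ PZ_n \ .
\ee
The following proof is a form of the sliding method \cite{bn}. The way a near minimum is followed backwards in time is familiar from ratio limit theorems for Markov chains, for which see \cite{ko}.

\begin{proposition}\label{P1}
For every $\eta>0$ there exists $k(\eta)$ such that every entire solution satisfies
\be\label{C3}
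U_{n+k}(x-\eta) \ \ge \ U_n(x) \qquad\text{for } k\ge k(\eta), \ n\in\Z, \ x\in\R .
\ee
\end{proposition}
\begin{proof}
The law $\tilde\mu$ is non-lattice, with mean zero and finite variance. The local limit theorem \cite{sh} therefore gives $\sqrt k\,\tilde\PP(-\eta\le S_k\le0)\to\eta/\sqrt{2\pi\sigma^2}$. Since $\mu$ and $\tilde\mu$ are equivalent, $\kappa=\PP(-\eta\le S_k\le0)$ is positive for all large $k$. We fix such a $k$ and let $V_n(x)=U_{n+k}(x-\eta)$.

Let $\theta$ be the infimum of $V_n(x)/U_n(x)$ over all points where $U_n(x)>0$. We have $U_{n+k}\ge P^kU_n$ and $U_n$ is non-increasing, so $\theta\ge\kappa$. Assume for contradiction that $\theta<1$, and define $Z_n$ by (\ref{A3}).

From (\ref{B2}) and the central limit theorem, $m^l\PP(S_l\ge0)\ge ce^{-r\sqrt l}$ for large $l$. We can therefore choose an integer $i$, then an integer $j>i$, and then $\delta>0$, so that
\be\label{D3}
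\theta^{-i}m^{ik}\,\PP(S_{ik}\ge0) \ > \ 2 \ , \qquad \theta^{j-i} \ \le \ m^{-ik} \ , \qquad j\delta\kappa^{-j} \ \le \ 1/2 \ .
\ee
By the definition of $\theta$ there is a point $(n,y_0)$ with $u_0=U_n(y_0)>0$ and $Z_n(y_0)\le\delta u_0$. From (\ref{B3}) we have $Z_n\ge P^kZ_{n-k}$. Hence there exists $y_1\in[y_0,y_0+\eta]$ with $Z_{n-k}(y_1)\le\delta u_0/\kappa$. Repeating this we obtain points
\be\label{E3}
y_l\in[y_{l-1},\,y_{l-1}+\eta] \quad\text{with}\quad Z_{n-lk}(y_l) \ \le \ \delta u_0\kappa^{-l} \ < \ 1, \qquad 1\le l\le j .
\ee
Let $u_l=U_{n-lk}(y_l)$. Since $y_l-\eta\le y_{l-1}$, it follows from (\ref{E3}) that
\be\label{F3}
u_{l-1} \ \le \ V_{n-lk}(y_l) \ \le \ \theta u_l+\delta u_0\kappa^{-l} \ .
\ee
Iterating (\ref{F3}) and using the last inequality of (\ref{D3}), we get $u_l\ge\theta^{-l}u_0/2$ for $l\le j$.

Since $u_j\le1$ we have $u_0\le2\theta^j$. The number $a=\theta^{-i}u_0/2$ therefore satisfies $a\le m^{-ik}$. Since $y_i\ge y_0$ it also satisfies $a\le u_i\le U_{n-ik}(y_0)$. Now (\ref{F2}) and (\ref{D3}) give
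\be\label{G3}
u_0 \ = \ U_n(y_0) \ \ge \ a\,m^{ik}\,\PP(S_{ik}\ge0) \ > \ u_0 \ ,
\ee
which is a contradiction. Hence $\theta\ge1$.
\end{proof}

Next we study the waves of speed zero, which are the proper fixed points of $\Phi$. The first part of the argument follows the treatment of the smoothing transformation in \cite{dl}. It uses Deny's theorem \cite{de} in the following form. Let $\nu$ be a finite positive measure whose support generates a dense subgroup of $\R$. Then a non-negative locally integrable solution of $f=f*\nu$ is almost everywhere a mixture of those exponentials $e^{-\la x}$ for which $\int e^{\la y}\nu(dy)=1$.

\begin{lem}\label{L3}
A proper fixed point $W$ of $\Phi$ is positive, and $W(x)\sim bxe^{-rx}$ as $x\to\infty$ for some $b\in(0,\infty)$.
\end{lem}
\begin{proof}
Positivity follows from $W\ge PW$ and $\PP(\xi>0)>0$. Fix $\la>r$ with $\La(\la)<\infty$. By (\ref{B2}) and the central limit theorem there exists $k$ with $m^k\PP(S_k\ge\sqrt k)\ge e^{-\la\sqrt k}$. Then (\ref{F2}) gives $W(x+\sqrt k)\ge e^{-\la\sqrt k}W(x)$ for all large $x$. Since $W$ is positive, bounded and monotone, it follows that
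\be\label{H3}
W(x-y) \ \le \ Ce^{\la y}W(x) \qquad\text{for } x\in\R, \ y\ge0 .
\ee
Let $z_j\to\infty$. By Helly's theorem a subsequence of the functions $W(z_j+\cdot)/W(z_j)$ converges pointwise to a monotone function $f$ with $f(0)=1$. We have $PAW\le W\le mPW$, so (\ref{H3}) and dominated convergence give $f=mPf$. The only zero of $\La$ is $r$, and hence $f(y)=e^{-ry}$ by Deny's theorem. Thus $w(x)=e^{rx}W(x)$ satisfies
\be\label{I3}
\lim_{x\to\infty}\frac{w(x-y)}{w(x)} \ = \ 1 \ , \qquad \frac{w(x-y)}{w(x)} \ \le \ C\max\{e^{(\la-r)y},e^{-ry}\} \ .
\ee

Let $q=\tilde Pw-w=e^{rx}(mPW-W)$. From (\ref{B2}) and (\ref{E2}),
\be\label{J3}
0 \ \le \ q \ \le \ m^{-1}\tilde P\big[e^{r\cdot}(mW-1)_+\big] \ .
\ee
The function $(mW-1)_+$ is bounded and vanishes for large $x$, so $q$ is integrable. Define $h(y)=\tilde\E(\xi-y)_+$ for $y\ge0$ and $h(y)=\tilde\E(y-\xi)_+$ for $y<0$. Then $h''=\tilde\mu-\delta_0$ and $\int h=\sigma^2/2$. The product of $h$ and the bound in (\ref{I3}) is integrable, because $\La(0)$ and $\La(\la)$ are finite. Hence $0<h*w\le Cw$, and $(h*w)(x)\sim\sigma^2w(x)/2$ as $x\to\infty$.

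Since $(h*w)''=q$, the function $h*w$ is convex. It is positive and tends to $0$ at $-\infty$. Its slope therefore increases from $0$ to the positive finite limit $\int q$, and the result follows.
\end{proof}

\begin{lem}\label{L4}
A proper fixed point of $\Phi$ is continuous, and any two are translates of each other.
\end{lem}
\begin{proof}
Let $V,W$ be proper fixed points with $\lim_{x\to\infty}V(x)/W(x)=\gamma\in(0,1]$. We show that $V\ge\gamma W$. Suppose instead that $\theta=\inf V/W<\gamma$. The function $Z$ of (\ref{A3}) satisfies $Z(-\infty)=1$ and $Z\ge P^lZ$ for every $l$. Since $\PP(\xi>0)>0$, it is bounded below by a positive constant on every half line $(-\infty,b]$. Hence so is $V/W-\theta$. The same is true on $(b,\infty)$ for large $b$, because $\gamma>\theta$. This contradicts the definition of $\theta$.

By Lemma \ref{L3} any two fixed points have $\gamma=1$ after a translation. They are then equal, since each dominates the other. Taking $V=W(\cdot+a)$ with $a>0$, we get $e^{-ra}W(x)\le W(x+a)\le W(x)$. Thus $W$ is continuous.
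\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Stationary laws exist by Lemma \ref{L2}. We extend a stationary system to all times $n\in\Z$, and write $Q^N_n$ for the quantile function of $U^N_n$. We translate the whole trajectory so that $Q^N_0(1/2)=0$. Since $\T^{\Z}$ is compact, every sequence $N\to\infty$ has a subsequence along which $(U^N_n)_{n\in\Z}$ converges in law. By Skorokhod's theorem we may assume that it converges almost surely, to a limit $(U_n)_{n\in\Z}$. Lemma \ref{L1} and the continuity of $\Phi$ show that the limit is an entire solution.

For $n<n'$ let $\Delta^N_{n,n'}=Q^N_{n'}(p)-Q^N_n(p)$, where $p$ is an independent uniform variable on $(0,1)$. By Lemma \ref{L2},
\be\label{K3}
\E\,\Delta^N_{n,n'} \ = \ (n'-n)\,v_N \ \le \ 0 \ .
\ee
By (\ref{G2}) the negative parts of these variables are uniformly integrable in $N$. Hence Fatou's lemma applies to them, and they are bounded in $L^1$. In particular $\Delta^N_{n,n'}\to\infty$ only with probability zero.

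We show that $U_0$ is proper. By (\ref{E2}) both limits $a_n=U_n(\pm\infty)$ satisfy $a_{n+1}=\min\{1,ma_n\}$. If $U_0(\infty)>0$, then $U_n\equiv1$ for some $n>0$, and $\Delta^N_{0,n}\to\infty$ when $p>1/2$. If $U_0(-\infty)<1$, then $U_{-n}(-\infty)<1/4$ for some $n>0$, and $\Delta^N_{-n,0}\to\infty$ when $1/4<p<1/2$. Both events therefore have probability zero.

It follows that $U_n$ is proper for all $n\ge0$. Hence for $0\le n<n'$ the variables $\Delta^N_{n,n'}$ converge almost surely to $\Delta_{n,n'}=Q_{U_{n'}}(p)-Q_{U_n}(p)$. From (\ref{K3}) and Fatou's lemma, $\E\Delta_{n,n'}\le0$. Proposition \ref{P1} gives $\Delta_{n,n'}\ge-\eta$ when $n'-n\ge k(\eta)$, and in that case $\E|\Delta_{n,n'}|\le2\eta$. Taking $k=k(\eta)$ we obtain
\be\label{M3}
\E|\Delta_{0,1}| \ \le \ \E|\Delta_{0,k+1}|+\E|\Delta_{1,k+1}| \ \le \ 4\eta \ .
\ee
Since $\eta>0$ is arbitrary, $\Phi U_0=U_1=U_0$ almost surely.

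Thus a proper fixed point $W$ exists. By Lemma \ref{L4} it is continuous and $U_0$ is a translate of it. Convergence in $\T$ to a continuous proper limit is uniform, so (\ref{D1}) holds along the subsequence. Hence it holds along the full sequence. Finally, Proposition \ref{P1} applied to a wave of speed $v$ gives $kv\ge-\eta$ for all large $k$, so $v\ge0$.
\end{proof}

\section{Estimates on a Cutoff Model}
From now on we make the assumptions of Theorem \ref{T2}. We take $N$ large and set
\be\label{A4}
L \ = \ \log N \ , \qquad \ve \ = \ N^{-1/30} \ .
\ee
The wave $W$ has an exponential right tail by Lemma \ref{L3}. It has an exponential left tail because $1-W\le P(1-AW)$, the function $1-AW$ vanishes near $-\infty$, and $\mu$ has exponential tails. Hence
\be\label{B4}
|Q_W(p)| \ \le \ C\log\frac1{p(1-p)} \ , \qquad 0<p<1 .
\ee
For proper $U$ with finite mean we define the growth rate of the mean,
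\be\label{C4}
\V(U) \ = \ \langle\Phi U\rangle-\langle U\rangle \ .
\ee
It is invariant under translation, and $\V(W)=0$.

For proper $H,U$ we write $H\preceq U$ if $Q_U-Q_H$ is non-increasing. This is the steepness order of \cite{kpp}, known in statistics as the dispersive order. We use two classical facts about convolution with a log-concave density. It preserves the order $\preceq$ (see \cite[Section 3.B]{ss}), and it maps log-concave functions to log-concave functions \cite{pr}. The steepness order was applied to branching random walks with log-concave steps in \cite{ba}. For the $N$-BBM its relation to the speed is used in \cite{bt}.

\begin{lem}\label{L5}
The map $\Phi$ preserves log-concavity and the order $\preceq$. If $H\preceq U$ and both have finite mean, then with $C_1=m^2/(m-1)$,
\be\label{D4}
d(\Phi U,\Phi H) \ \le \ C_1\,[\V(U)-\V(H)] \ .
\ee
\end{lem}
\begin{proof}
We first consider $\Phi_J^+$, taking $J=1$ and $P_1=P$ in discrete time. Let $\gamma=m^{1/J}$. The map $A_{1/J}$ replaces the quantile function $Q(p)$ by $Q(p/\gamma)$. It preserves the order and log-concavity, and so does $P_{1/J}$.

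The map $P_{1/J}$ does not change the difference of two means. Suppose that $G\preceq G'$, and let $g=Q_{G'}-Q_G$. Since $g$ is non-increasing, the map $A_{1/J}$ increases the difference of the means by
\begin{align*}
\int_0^1g(p/\gamma)\,dp-\int_0^1g(p)\,dp \ &\ge \ (1-1/\gamma)\int_0^1[g(p/\gamma)-g(1/\gamma)]\,dp \\
&\ge \ (1-1/\gamma)\ d(A_{1/J}G',A_{1/J}G) \ .
\end{align*}
Each later factor $A_{1/J}P_{1/J}$ multiplies the distance $d$ by at most $\gamma$. The total increase over the $J$ factors is therefore at least $J(1-1/\gamma)\,m^{-1}d(\Phi_J^+U,\Phi_J^+H)$. Since $J(1-1/\gamma)\ge1-1/m$, this proves the lemma for $\Phi_J^+$.

In continuous time we let $J\to\infty$. The order and log-concavity pass to the limit. So does (\ref{D4}), because $PU\le\Phi_J^+U\le APU$ and hence $\|\Phi_J^+U-\Phi U\|_1\to0$, and similarly for $H$.
\end{proof}

We define the cutoff $TG$ of a proper function $G$ by
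\be\label{E4}
TG \ = \ \min\Big\{1,\frac{G}{1-\ve}\Big\}\,1_{\{G>\ve\}} \ , \qquad Q_{TG}(p) \ = \ Q_G\big(\max\{\ve,(1-\ve)p\}\big) \ .
\ee
The {\it cutoff model} is the recursion
\be\label{F4}
H_{n+1} \ = \ T\Phi H_n \ , \qquad H_0 \ = \ 1_{(-\infty,\ell)} \ .
\ee
Here $\ell=\alpha L$, where $\alpha>0$ is a small constant which is fixed in Lemma \ref{L7}.

\begin{lem}\label{L6}
For every $n\ge0$ the function $H_n$ is log-concave, and $H_{n+1}\preceq\Phi H_n\preceq W$. The function $Q_{H_n}$ has oscillation at most $CL$ and Lipschitz constant at most $\ve^{-3}$. Furthermore
\be\label{G4}
\langle H_{n+1}\rangle-\langle H_n\rangle \ \le \ \V(H_n)+C\ve L \ .
\ee
\end{lem}
\begin{proof}
The function $H_0$ is log-concave, and $H_0\preceq W$ since $Q_{H_0}$ is constant. Assume that $H_n$ is log-concave and $H_n\preceq W$. By Lemma \ref{L5} the same holds for $G=\Phi H_n$, and (\ref{E4}) shows that $H_{n+1}=TG$ is log-concave.

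The log-concavity of $G$ implies that the non-decreasing function $s\mapsto Q_G(e^{-s})$ is concave on $(0,\infty)$. Hence $Q_G(p)-Q_G((1-\ve)p)$ is non-increasing in $p$. By (\ref{E4}) the function $Q_G((1-\ve)p)-Q_{TG}(p)$ is also non-increasing. Thus $TG\preceq G\preceq W$, which completes the induction.

Since $G\preceq W$, every increment of $Q_G$ is bounded by the corresponding increment of $Q_W$. The oscillation bound follows from this and (\ref{B4}). By concavity, the slope of $s\mapsto Q_G(e^{-s})$ in the region $e^{-s}\le1-\ve$ is at most
\[
\frac{2}{\ve}\,\big[Q_G(1-\ve)-Q_G(1-\ve/2)\big] \ \le \ \frac{CL}{\ve} \ .
\]
Hence $Q_G$ has Lipschitz constant at most $CL\ve^{-2}\le\ve^{-3}$ on $[\ve,1-\ve]$, and so does $Q_{TG}$ on $(0,1)$. Finally
\[
\langle TG\rangle-\langle G\rangle \ \le \ \int_0^1\big[Q_W((1-\ve)p)-Q_W(p)\big]\,dp \ \le \ C\ve L \ ,
\]
which gives (\ref{G4}).
\end{proof}

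The next lemma is the order of magnitude of the velocity shift found in \cite{bd1}.
\begin{lem}\label{L7}
If $\alpha$ is small enough, there exists $n_*\le L^3$ such that $\V(H_{n_*})\ge-C/L^2$.
\end{lem}
\begin{proof}
Let $q(x)=1-x^2/\ell^2$ and $\phi=(q_+)^2$. We first show that for large $\ell$,
\be\label{H4}
\tilde P\phi \ \ge \ (1-C_2/\ell^2)\,\phi \ ,
\ee
where $C_2$ depends only on $\tilde\mu$. We may assume that $|x|<\ell$. Let $Y=q(x-\xi)-q(x)=(2x\xi-\xi^2)/\ell^2$. The inequality $(b+y)_+^2\ge b^2+2by+y_+^2$, valid for $b\ge0$, gives
\be\label{I4}
\tilde P\phi(x) \ \ge \ q(x)^2-2\sigma^2q(x)/\ell^2+\tilde\E\,Y_+^2 \ .
\ee
If $|x|\le\ell/2$, then $q(x)\ge3/4$ and (\ref{H4}) follows. If $|x|>\ell/2$, then $Y\ge|\xi|/(2\ell)$ whenever $\xi$ has the sign of $x$ and $|\xi|\le\ell/2$. Hence $\tilde\E Y_+^2\ge c/\ell^2$, and (\ref{H4}) follows from $c-2\sigma^2q\ge-\sigma^4q^2/c$.

Let $a_n=m^{-1}e^{-r\ell}(1-C_2/\ell^2)^n$. We claim that
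\be\label{J4}
H_n(x) \ \ge \ \psi_n(x) \ = \ e^{-rx}\big[a_n\phi(x)-n\ve e^{r\ell}\big] \ , \qquad x\in\R .
\ee
We have $\psi_n\le1/m$ everywhere and $\psi_n\le0$ on $[\ell,\infty)$, so the claim holds for $n=0$. If it holds for $n$, then (\ref{B2}) and (\ref{H4}) give
\[
\Phi H_n \ \ge \ mP(\psi_n)_+ \ \ge \ mP\psi_n \ \ge \ e^{-rx}\big[a_{n+1}\phi-n\ve e^{r\ell}\big] \ .
\]
Now $TG\ge G-\ve$, and $\ve\le\ve e^{r\ell}e^{-rx}$ for $x\le\ell$. This proves (\ref{J4}) for $n+1$.

Let $K=\lceil\ell^3\rceil$. Then $a_K\ge e^{-C_3\ell}$ for large $\ell$, with $C_3$ independent of $\alpha$. We fix $\alpha<1$ so that $(C_3+r)\alpha<1/30$. For large $N$ we then have $\psi_K(0)>0$, so $Q_{H_K}$ takes a positive value. The oscillation bound of Lemma \ref{L6} gives $\langle H_K\rangle\ge-CL$. Since $\langle H_0\rangle=\ell$, summation of (\ref{G4}) yields $\sum_{n<K}\V(H_n)\ge-CL$. One of the $K$ terms is therefore at least $-C/L^2$.
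\end{proof}

We can now compare an arbitrary approximate solution with the cutoff model. Errors in the supremum norm may grow by a factor $m$ at each step, so they cannot be followed directly for $L^3$ steps. We show that errors in the order $\preceq$ only add up.

\begin{proposition}\label{P2}
Let $U_0,\dots,U_{n_*}$ be any proper functions with finite means, and let $e_n=\|U_{n+1}-\Phi U_n\|_\infty$. Then
\be\label{K4}
d(\Phi U_{n_*},W) \ \le \ C_1\V(U_{n_*})+\frac{C}{L^2}+\frac{C}{\ve^3}\sum_{n<n_*}e_n \ .
\ee
\end{proposition}
\begin{proof}
We measure the failure of $H\preceq U$ by
\be\label{M4}
\omega(U,H) \ = \ \sup_{p\le p'}\big\{[Q_H(p)-Q_H(p')]-[Q_U(p)-Q_U(p')]\big\} \ .
\ee
Suppose that $\omega=\omega(U,H)$ is finite. Let $\tilde U$ have the quantile function $Q_H(p)+\sup_{p'\ge p}(Q_U-Q_H)(p')$. Then
\be\label{N4}
H \ \preceq \ \tilde U \ , \qquad U \ \le \ \tilde U \ \le \ U(\cdot-\omega) \ .
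\ee
Conversely, the existence of such a function $\tilde U$ implies that $\omega(U,H)\le\omega$. The map $\Phi$ preserves the relations (\ref{N4}), so $\omega(\Phi U,\Phi H)\le\omega(U,H)$.

Let $\omega_n=\omega(U_n,H_n)$. We have $\omega_0=0$ since $Q_{H_0}$ is constant. From $H_{n+1}\preceq\Phi H_n$ and the previous paragraph, $\omega(\Phi U_n,H_{n+1})\le\omega_n$. If $p'-p>2e_n$, then (\ref{C2}) and the Lipschitz bound of Lemma \ref{L6} give
\begin{align*}
Q_{U_{n+1}}(p)-Q_{U_{n+1}}(p') \ &\ge \ Q_{\Phi U_n}(p+e_n)-Q_{\Phi U_n}(p'-e_n) \\
&\ge \ Q_{H_{n+1}}(p)-Q_{H_{n+1}}(p')-\omega_n-2\ve^{-3}e_n \ .
\end{align*}
If $0\le p'-p\le2e_n$, the first expression is non-negative and the last is non-positive. Hence $\omega_{n+1}\le\omega_n+2\ve^{-3}e_n$, and
\be\label{O4}
\omega_{n_*} \ \le \ 2\ve^{-3}\sum_{n<n_*}e_n \ .
\ee

Now take $U=U_{n_*}$, $H=H_{n_*}$ and $\omega=\omega_{n_*}$ in (\ref{N4}). Then $d(\Phi U,\Phi\tilde U)\le\omega$ and $\V(\tilde U)\le\V(U)+\omega$. We apply Lemma \ref{L5} to the pairs $H\preceq\tilde U$ and $H\preceq W$ to obtain
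\[
d(\Phi U,W) \ \le \ \omega+d(\Phi\tilde U,\Phi H)+d(\Phi H,\Phi W) \ \le \ \omega+C_1\big[\V(U)+\omega-2\V(H)\big] \ .
\]
The result follows from (\ref{O4}) and Lemma \ref{L7}.
\end{proof}

\section{Bounds on the Rate of Selection-Proof of Theorem 1.2}
In this section the particle system is stationary. We first strengthen Lemma \ref{L1} to an estimate in $L^1$.
\begin{lem}\label{L8}
Let $\delta_N=\E\|U^N_1-\Phi U^N_0\|_1$. Then
\be\label{A5}
|v_N-\E\,\V(U^N_0)| \ \le \ \delta_N \ \le \ CLN^{-1/6} \ .
\ee
\end{lem}
\begin{proof}
The first inequality follows from (\ref{C4}). For the second we condition on the initial configuration and take $b>0$. By Lemma \ref{L1} the interval $[x_N(0)-b,\,x_1(0)+b]$ contributes at most $C(D_0+2b)N^{-1/6}$ to the integral. By (\ref{E2}) and (\ref{H2}) its complement contributes at most $2m\,\E(|\xi|-b)_+\le Ce^{-cb}$. We take $b$ to be a large multiple of $L$ and use Lemma \ref{L2}.
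\end{proof}

For binary branching with independent steps the next bound is contained in \cite{bg}. We give a short proof which covers all the models of Theorem \ref{T2}.
\begin{lem}\label{L9}
For large $N$ one has $v_N\le-c/L^2$.
\end{lem}
\begin{proof}
We may assume that $v_N\ge-1/L^2$. Let $a,b$ be large constants, and set $n=\lceil bL^2\rceil$ and $R=M_n/M_0$. Since $\E R\le1$, we have from (\ref{J2}) that $\E|\log R|\le2+rn/L^2$. Let $\mathcal E$ be the event $x_N(n)\ge x_1(0)-aL$. The number $r^{-1}\log M_n$ lies between $x_N(n)$ and $x_1(n)$, and so
\[
x_1(0)-x_N(n) \ \le \ D_0+D_n+r^{-1}|\log R| \ .
\]
By Lemma \ref{L2} and Markov's inequality we can fix $a$, independently of $b$, so that $\PP(\mathcal E^c)\le1/100$ for all large $N$.

On $\mathcal E$ every particle at time $n$ has displacement at least $-aL$ from its ancestor at time $0$. The first coupling therefore gives $\E[R;\mathcal E]\le\tilde\PP(S_n\ge-aL)$. By the central limit theorem we can fix $b$ so that this is at most $16/25$ for large $N$. The Schwarz inequality now yields
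\[
\E\sqrt R \ \le \ \E[R;\mathcal E]^{1/2}+\PP(\mathcal E^c)^{1/2} \ \le \ 9/10 \ .
\]
From (\ref{J2}) and Jensen's inequality, $rn\,v_N\le2\log(9/10)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We apply Proposition \ref{P2} to $U^N_0,\dots,U^N_{n_*}$ and take expectations. By Lemma \ref{L1} and (\ref{A4}), the last term of (\ref{K4}) has expectation at most $CL^3N^{-1/15}$. Stationarity and Lemma \ref{L8} then give
\be\label{B5}
\E\,d(U^N_0,W) \ \le \ \E\,d(\Phi U^N_{n_*},W)+\delta_N \ \le \ C_1v_N+C/L^2 \ .
\ee
Since $v_N\le0$, this is the upper bound in (\ref{F1}).

For the lower bound, (\ref{E2}) implies that $|\V(U)-\V(U')|\le(m+1)\|U-U'\|_1$. Since $\V$ vanishes on every translate of $W$, we have $|\V(U)|\le(m+1)\,d(U,W)$. Lemmas \ref{L8} and \ref{L9} now give
\be\label{C5}
(m+1)\,\E\,d(U^N_0,W) \ \ge \ |v_N|-\delta_N \ \ge \ c/L^2
\ee
for large $N$.
\end{proof}

\begin{rem}
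The non-lattice condition cannot be dropped from Theorem \ref{T1} as stated. Without it a stationary cloud can live on a lattice, and its tail cannot approach a continuous profile. Log-concavity is used only for the rate. We have not proved (\ref{F1}) for general displacement laws, and we have not shown that $(\log N)^2\,\E\,d(U^N_0,W)$ has a limit.
\end{rem}

\end{document}
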